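\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{quest}{Question}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\A}{{\cal A}}
\newcommand{\F}{{\cal F}}
\newcommand{\Res}{\operatorname{Res}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\bf THE RATIONAL KONTSEVICH INTEGRAL\\ DETECTS THE ORIENTATION OF KNOTS}\\
\vspace{.2in}
{\footnotesize ABSTRACT}\\
{\ }\\
\parbox{4.5in}{\footnotesize \ \ \ \ \ Quantum invariants cannot tell a knot from its reverse, and it
is conjectured that the Kontsevich integral cannot either. Garoufalidis and Kricker lifted the
Kontsevich integral to a series of trivalent graphs labeled by rational functions. We prove that this
lift does detect orientation, in every $S$-equivalence class of knots with nontrivial Alexander
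polynomial. For suitable Alexander polynomials it does so at three loops, where the Kontsevich
integral itself is known not to. The proof takes iterated residues at the roots of the Alexander
polynomial. Using intersection graphs, we also show that the number of independent invariants
obtained in this way grows factorially with the number of loops. The corresponding question for
Vassiliev invariants remains open.}
\end{center}

\section{Introduction} \label{S:intro}

A Vassiliev invariant is determined, up to invariants of lower order, by its {\it weight system}, a
function on chord diagrams satisfying the 1-term and 4-term relations. In characteristic zero, all
of these invariants are contained in the Kontsevich integral. Its logarithm can be written as a series
of connected unitrivalent diagrams modulo the $AS$ and $IHX$ relations. We refer to
Bar-Natan~\cite{bn} for this theory. The univalent vertices of a diagram are its {\it legs}, and its
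first Betti number is its number of {\it loops}.

Chmutov, Duzhin and Lando~\cite{cdl} conjectured that weight systems depend only on the intersection
graph of a chord diagram, and proved this when the graph is a tree. Mellor~\cite{me} proved it when
the graph has one cycle. The conjecture fails in general. Two diagrams have the same graph exactly
when they are related by mutations, and some weight systems detect mutation (see \cite{cl}).

The simplest mutation, the reflection of the entire diagram, is still not understood. It corresponds
to replacing a knot $K$ by its {\it reverse} $-K$, the same knot with the opposite orientation. On
unitrivalent diagrams it acts by $(-1)^{\rm legs}$. Knots with $K\ne -K$ have been known since
Trotter~\cite{tr}, and if Vassiliev invariants do not detect orientation then they do not even
separate unoriented knots~\cite{ku1}. For knots, the results in the literature are negative.
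Orientation is not detected by:
\begin{itemize}
\item the quantum invariants coming from simple Lie algebras (see \cite{bn,ku1});
\item the terms of the Kontsevich integral of degree at most 12 (Kneissler~\cite{kn});
\item the terms with at most three loops (Moskovich and Ohtsuki~\cite{mo}), or with four loops
(Kuperberg~\cite{ku2}).
\end{itemize}
There are positive results for links with at least six components (Lin~\cite{lin}) and for string
links (Duzhin and Karev~\cite{dk}).

This paper gives a positive result for knots. The $g$-loop part of the Kontsevich integral is the
Taylor expansion at $t=1$ of a knot invariant made of rational functions. We will show that the
orientation of a knot can be read from the poles of these functions.

\section{Beaded Diagrams} \label{S:beads}

Let $R$ be the ring of functions in $\C(t)$ with no pole at $t=1$.

\begin{defn}
A {\bf beaded diagram} is a connected trivalent graph, with a cyclic order at each vertex, in which
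every edge $e$ is oriented and labeled by a {\bf bead} $f_e\in R$. For $g\ge2$, the space $\A_g$ is
spanned by the beaded diagrams with $g$ loops, modulo:
\begin{itemize}
\item linearity in each bead;
\item reversing an edge and replacing its bead $f(t)$ by $f(t^{-1})$;
\item multiplying the three beads at a vertex by $t$, if all three edges point away from it;
\item the $AS$ relation, and the $IHX$ relation at any edge whose bead is $1$.
\end{itemize}
We write $\iota$ for the involution of $\A_g$ which replaces $t$ by $t^{-1}$ in every bead.
\end{defn}

Following a conjecture of Rozansky, Kricker~\cite{kr} and Garoufalidis and Kricker~\cite{gk}
constructed the {\it rational Kontsevich integral}, an invariant of oriented knots. We denote the
$g$-loop part of its logarithm by $Z_g(K)\in\A_g$. (The beads in \cite{gk} lie in a subring of $R$.
Enlarging the ring can only lose information, so our theorems hold for the original invariant too.)
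The {\it hair map} substitutes $t=e^h$ and replaces $h^n$ by $n$ legs attached to the edge. The
Kontsevich integral is recovered from the Alexander polynomial $\Delta_K$ and the images of the
$Z_g(K)$ under this map.

Recall that two knots are $S$-equivalent if their Seifert matrices agree up to congruence and
stabilization. Our main result is the following.

\begin{thm} \label{T:main}
Let $K$ be any knot with $\Delta_K\neq1$. Then there are a number $g$ and infinitely many knots $K'$,
all $S$-equivalent to $K$, such that
$$Z_g(K')\neq Z_g(-K').$$
If some root of $\Delta_K$ is not a root of unity, we can take $g=8$.
\end{thm}

The theorem applies in particular when $K=-K$, and then the Seifert form does not distinguish $K'$
from $-K'$. In Section~\ref{S:size} we will see that three loops suffice when $\Delta_K$ has three
multiplicatively independent roots, and we will give an explicit example.

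\section{Claspers and the Surgery Formula} \label{S:claspers}

We need only one property of $Z_g$, which we now recall. Draw a Seifert surface for $K$ as a disk with
bands, and let $\ell_1,\dots,\ell_m$ be small meridians of the bands. Lift them to one copy of the
complement of the surface in the infinite cyclic cover. The equivariant linking numbers of the lifts
form a hermitian matrix $B(t)$ with entries in $\Delta_K^{-1}\Z[t^{\pm1}]$. Put $\Lambda=\C[t^{\pm1}]$,
regard the $\ell_j$ as a basis of $\Lambda^m$, and set
$$B(x,y)=x(t)^TB(t)\,y(t^{-1})\qquad(x,y\in\Lambda^m).$$
The $\ell_j$ generate the Alexander module, and $B$ modulo $\Lambda$ is the Blanchfield form, which is
nondegenerate~\cite{bl}.

\begin{defn}
Let $T$ be a connected unitrivalent diagram with $2g-2$ trivalent vertices and a positive even number
of legs, each labeled by an element of $\Lambda^m$. Its {\bf contraction} $\langle T\rangle\in\A_g$ is
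the sum over all ways of joining the legs in pairs. An edge from a leg $x$ to a leg $y$ receives the
bead $B(x,y)$, and all other edges receive the bead $1$.
\end{defn}

Suppose that each label has the form $t^n\ell_j$. Then $T$ can be realized as a clasper $C$ in the
complement of $K$ (see \cite{ha}). Its leaves are parallel copies of the $\ell_j$. It misses the
Seifert surface, except that the edge leading to a leaf labeled $t^n\ell_j$ winds $n$ times around
$K$. Each leaf bounds a disk in $S^3$ missing the rest of $C$, so surgery on $C$ gives a new knot
$K_C$ in $S^3$. This is a {\it null move} in the sense of Garoufalidis and Rozansky.

\begin{prop}[\cite{gk,gr}; see also \cite{mou}] \label{P:surgery}
The surgery preserves the $S$-equivalence class and the equivariant linking numbers, and
$$Z_g(K_C)-Z_g(K)=\pm\langle T\rangle,$$
with a sign depending only on the clasper.
\end{prop}

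Put $\delta_g(K)=Z_g(K)-Z_g(-K)$. Reversing $K$ replaces the deck transformation $t$ by $t^{-1}$.
Applying Proposition~\ref{P:surgery} to both orientations therefore gives
\begin{equation} \label{E:delta}
\delta_g(K_C)-\delta_g(K)=\pm\bigl(\langle T\rangle-\iota\langle T\rangle\bigr).
\end{equation}
Call a linear functional $\Phi$ on $\A_g$ {\it odd} if $\Phi\circ\iota=-\Phi$.

\begin{lem} \label{L:criterion}
Suppose $\Phi$ is odd and $\Phi\langle T\rangle\ne0$ for some $T$ with labels in $\Lambda^m$. Then
$\delta_g(K')\neq0$ for infinitely many knots $K'$ which are $S$-equivalent to $K$.
\end{lem}
{\sc Proof:} The contraction is $\C$-linear in each label, so we may assume that all labels have the
form $t^n\ell_j$. Let $K_k$ be the result of surgery on $k$ copies of the clasper. By
(\ref{E:delta}), $\Phi(\delta_g(K_k))=\Phi(\delta_g(K))\pm2k\,\Phi\langle T\rangle$. These numbers are
distinct, so the knots are distinct and at most one has $\delta_g=0$. $\Box$

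\medskip
From now on, ``pole'' means a pole in $\C^*$. Note that $\pm1$ are never roots of $\Delta_K$.

\begin{lem} \label{L:labels}
Let $\alpha_1,\dots,\alpha_k$ be roots of $\Delta_K$ such that the $2k$ numbers $\alpha_i^{\pm1}$ are
distinct. There are $x_i,y_i\in\Lambda^m$ such that $B(x_i,y_i)$ has a simple pole at $\alpha_i$ and no
other pole. Apart from the $B(x_i,y_i)$ and $B(y_i,x_i)$, all pairings among these vectors lie in
$\Lambda$.
\end{lem}
{\sc Proof:} The complex Alexander module is the sum of the generalized eigenspaces of $t$. Those for
$\alpha$ and $\beta$ are orthogonal under the Blanchfield form unless $\alpha\beta=1$. Let $x_i$
represent an eigenvector with eigenvalue $\alpha_i$. By nondegeneracy there is a $y_i$, representing a
generalized eigenvector for $\alpha_i^{-1}$, with $B(x_i,y_i)\notin\Lambda$. Since
$(t-\alpha_i)B(x_i,y_i)\in\Lambda$, we are done. $\Box$

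\section{Flags and Residues: Definitions and Results} \label{S:flags}

Let $\Gamma$ be a connected trivalent graph with $g$ loops, and let $H=H^1(\Gamma;\Z)$. An oriented
edge $e$ defines a class in $H$, which we also call $e$. We write $t^v$ for the element $v$ of the
group algebra of $H$. A beaded diagram $D$ on $\Gamma$ then defines a rational function
$$F_D=\prod_e f_e(t^e).$$

\begin{defn}
Let $s$ be $g-1$ or $g$. A {\bf flag} $\F$ of length $s$ on $\Gamma$ is a basis $(v_1,\dots,v_g)$ of
$H$ together with a homomorphism $P:E_s\to\C^*$, where $E_i$ is the subgroup generated by
$v_1,\dots,v_i$. The flag is unchanged if we add to each $v_i$ an element of $E_{i-1}$. The flag
$-\F$ has basis $(-v_1,\dots,-v_g)$ and homomorphism $v\mapsto P(-v)$.
\end{defn}

Given a flag, substitute $t^{v_i}=P(v_i)e^{h_i}$ for $i\le s$ in $F_D$, and also $t^{v_g}=u$ if
$s=g-1$. Expand the result as a Laurent series in $h_1$. Expand its coefficients in $h_2$, and so on,
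ending with $u$ if it is present. We define $\Res_\F D$ to be the coefficient of
$(h_1\cdots h_s)^{-1}u^0$. This is an iterated residue in the sense of Parshin~\cite{pa}.

The residue does not depend on the basis representing the flag. Indeed, adding $v_j$ to $v_i$, where
$j<i\le s$, changes the expansion by the operator $\exp(-h_j\,\partial/\partial h_i)$, and a
derivative in $h_i$ has no $h_i^{-1}$ term. For $i=g>s$ it rescales $u$ and applies
$\exp(-h_j\,u\,\partial/\partial u)$, and neither operation changes the coefficient of $u^0$.

\begin{defn}
A {\bf flagged weight system} is a complex function $W(\Gamma,\F)$ on isomorphism classes of
vertex-oriented graphs with a flag, which satisfies $AS$ and $IHX$. In the $IHX$ relation, the
cohomology groups of the three graphs are identified by contracting the middle edge. We call $W$
{\bf odd} if $W(\Gamma,-\F)=-W(\Gamma,\F)$.
\end{defn}

This is a variant of the weight systems on graphs with a homology basis used in \cite{ku2}.

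Our examples come from Bar-Natan's construction of surfaces from diagrams~\cite{bn}. A
{\it thickening} of $\Gamma$ is obtained by reversing the cyclic order at some set of vertices and
forming the resulting oriented ribbon surface $S$. Its sign ${\rm sgn}(S)$ is $-1$ to the number of
reversed vertices. Let $c(S,\F)$ be any function which depends only on the oriented surface and the
flag in $H^1(S;\Z)=H$. Then
\begin{equation} \label{E:thick}
W_c(\Gamma,\F)=\sum_S{\rm sgn}(S)\,c(S,\F)
\end{equation}
is a flagged weight system. The $AS$ relation is clear. In an $IHX$ relation, each of the six cyclic
orders on the four outer half-edges occurs twice, with opposite signs.

We now choose $c$. Fix a root $\alpha$ of $\Delta_K$, and let $N\le\infty$ be its multiplicative
order. If $N=\infty$, let $q=3$. Otherwise $N$ is not a prime power, because $\Delta_K(1)=\pm1$, and we
let $q$ be an odd prime dividing $N$. In both cases $N\ge2q$, and $\alpha^n$ determines $n$ modulo
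$q$. Put
$$g=q+5,\qquad r=q+2,\qquad \chi(n)=\cos(2\pi n/q),$$
$$(\lambda_0,\dots,\lambda_r)=(0,1,\dots,q-3,\ q-2,q-2,\ q-1,q-1,q-1).$$
For $q=3$ this sequence is $(0,1,1,2,2,2)$.

For $v\in H^1(S;\Z)$ let $\partial v=\sum_d v(d)\,d$, a formal sum over the oriented boundary
components $d$ of $S$. The kernel of $\partial$ is the cohomology of the closed surface obtained by
capping off $S$, so it has an intersection form $v\cdot v'$.

\begin{defn} \label{D:c}
A flag of length $g-1$ on $S$ is {\bf admissible} if $S$ has $r+2$ boundary components, and we can
number them $d_0,\dots,d_{r+1}$ and choose the basis so that:
\begin{itemize}
\item $\partial v_i=d_i-d_0$ and $P(v_i)=\alpha^{\lambda_i}$ for $1\le i\le r$;
\item $\partial v_{r+1}=\partial v_{r+2}=0$;
\item $P(v_{r+1})=\alpha^q$ and $P(v_{r+2})=\alpha^n$ for some integer $n$.
\end{itemize}
In this case we put $c(S,\F)=(v_{r+1}\cdot v_{r+2})\,\chi(n)$. For all other flags, $c(S,\F)=0$.
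\end{defn}

Such a surface has genus one. Since $\partial$ is injective on $E_r$, the flag determines $v_{r+1}$,
and it determines $v_{r+2}$ up to multiples of $v_{r+1}$. Hence $c$ is well defined.

We will prove three propositions.

\begin{prop} \label{P:residue}
For any flagged weight system $W$, the sum
$$\Phi_W(D)=\sum_\F W(\Gamma,\F)\,\Res_\F D$$
is finite and defines a linear functional on $\A_g$. If $W$ is odd, so is $\Phi_W$.
\end{prop}

\begin{prop} \label{P:odd}
The weight system $W_c$ given by Definition~\ref{D:c} is odd.
\end{prop}

\begin{prop} \label{P:wheel}
Let $x,y$ be the vectors given by Lemma~\ref{L:labels} for the root $\alpha$. Let $T$ be the wheel with
$2q+8$ legs, labeled by the cyclic word
$$M=x^2\,y\,x^q\,y\,x^2\,y^{q+2}.$$
Then $\Phi_{W_c}\langle T\rangle\ne0$.
\end{prop}

Together with Lemma~\ref{L:criterion}, these propositions give Theorem~\ref{T:main}.

\section{Proof of the Main Theorem} \label{S:proof}

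We first determine which flags can have a nonzero residue.

\begin{lem} \label{L:support}
If $\Res_\F D\ne0$, then for each $i\le s$ there is an edge $e\in E_i-E_{i-1}$ such that $P(e)$ is a
pole of $f_e$.
\end{lem}
{\sc Proof:} If $e\notin E_s$, the factor $f_e(t^e)$ becomes a power series in the $h_i$ with
coefficients in $\C(u)$. If $e=\sum n_iv_i\in E_s$, it becomes a power series divided by a power of
$L=\sum n_ih_i$. The denominator occurs only if $P(e)$ is a pole of $f_e$, and then $e\neq0$ because
$1$ is not a pole. In the expansion of $1/L$, only the last variable appearing in $L$ has negative
exponents. Since every $h_i$ must appear with exponent $-1$, the lemma follows. $\Box$

\medskip
{\sc Proof of Proposition~\ref{P:residue}:} The edges in Lemma~\ref{L:support} determine the direct
summands $E_i$, and the poles determine $P$ on a subgroup of finite index in $E_s$. So only finitely
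many flags contribute.

The function $F_D$ is linear in each bead, and is unchanged by reversing an edge and conjugating its
bead. It is also unchanged by multiplying the beads at a vertex by $t$, because the three outgoing
edges sum to zero in $H$. All terms of an $AS$ or $IHX$ relation have the same function $F_D$, so these
relations follow from those for $W$. Finally, $\Res_\F(\iota D)=\Res_{-\F}D$, which gives the last
statement. $\Box$

\medskip
{\sc Proof of Proposition~\ref{P:odd}:} Let $\bar S$ be $S$ with the opposite orientation. It is a
thickening with the same sign as $S$, since $\Gamma$ has an even number of vertices. Passing from
$(S,\F)$ to $(\bar S,-\F)$ negates both the $v_i$ and the boundary components. So it preserves
admissibility and the number $n$. It reverses the sign of $v_{r+1}\cdot v_{r+2}$. Thus
$c(\bar S,-\F)=-c(S,\F)$, and we sum over $S$. $\Box$

\medskip
{\sc Proof of Proposition~\ref{P:wheel}:} The number $\Phi_{W_c}\langle T\rangle$ is a sum over pairings
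of the legs, thickenings and flags. We reduce it to a short list of terms in four steps.

\medskip
{\sc Step 1: The flags.} A pairing adds $g-1=r+2$ edges to the wheel, which we call {\it chords}. By
Lemma~\ref{L:support}, all of them must have poles. So each chord runs from an $x$ to a $y$ and carries
the bead $f=B(x,y)$. The chords are part of a basis of $H$. Hence the flags with nonzero residue have
the form
$$(\epsilon_1e_1,\dots,\epsilon_{r+2}e_{r+2},\pm v),\qquad P(e_i)=\alpha .$$
Here $e_1,\dots,e_{r+2}$ is an ordering of the chords, $\epsilon_i=\pm1$, and $v$ completes the basis.
The residue is $\rho^{r+2}\prod\epsilon_i$, where $\rho\ne0$ is the residue of $f(\alpha e^h)$ at $h=0$.

\medskip
{\sc Step 2: Admissibility.} In a thickening $S$, the element $\partial e$ is the difference of the
boundary components on the two sides of the chord $e$. We regard $e$ as a directed edge between these
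components. Suppose the flag is admissible, take the basis $v_i$ of Definition~\ref{D:c}, and put
$v_0=0$.

For $i\le r$ we have $\epsilon_ie_i\equiv v_i$ modulo $E_{i-1}$, so $\partial(\epsilon_ie_i)=d_i-d_j$ with
$j<i$. As $\partial$ is injective on $E_r$, this gives $\epsilon_ie_i=v_i-v_j$, and hence
$\alpha^{\epsilon_i}=\alpha^{\lambda_i-\lambda_j}$. Since $0\le\lambda_i-\lambda_j<q$ and $N\ge2q$, we
get $\epsilon_i=1$ and $\lambda_i=\lambda_j+1$. Thus the first $r$ chords form a tree on
$d_0,\dots,d_r$, directed away from $d_0$, with $d_i$ at level $\lambda_i$.

Likewise $v_{r+1}=\epsilon_{r+1}z$, where $z=e_{r+1}+v_i-v_j$ for some $i,j\le r$. The condition
$P(v_{r+1})=\alpha^q$ forces $1+\lambda_i-\lambda_j=q$. So $e_{r+1}$ runs from the top level to $d_0$, and
$z$ is a directed cycle of length $q$. The sign $\epsilon_{r+1}$ must be $1$, unless $N=2q$, when both
signs are allowed. Finally $v_{r+2}\equiv\epsilon_{r+2}z'$ modulo $z$, where $z'$ is the cycle formed by
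$e_{r+2}$ and the tree. Both values of $\epsilon_{r+2}$ are allowed.

Conversely, a tree with these level sizes and two such further chords give admissible flags, for
exactly $2!\,3!$ orderings of the tree. Since $\chi$ is even, each of these flags satisfies
\begin{equation} \label{E:term}
c(S,\F)\,\Res_\F D=\rho^{r+2}\,(z\cdot z')\,\chi(n),\qquad P(z')=\alpha^n .
\end{equation}

\medskip
{\sc Step 3: The surface.} None of the first $r+1$ chords touches $d_{r+1}$, and the last chord touches
it on both sides or on neither. Suppose it were both. Then $d_{r+1}$ would also be a boundary component
of the thickened theta graph made of the wheel and the last chord, running twice along that chord.
A thickened theta graph with such a component has connected boundary. So $d_{r+1}$ would meet the other
chords, which is impossible.

Hence $d_{r+1}$ is one side of the wheel, and all legs lie on the other side. There are two such
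thickenings, both of sign $+1$. After summing over pairings they contribute equally, because the cyclic
word $M$ equals its reversal.

Cap off $S$ to obtain a torus. The arcs dual to the chords form a directed graph $G$ on this torus,
with vertices $d_0,\dots,d_r$ and a single face. Walking around the face and writing $x$ for a forward
step and $y$ for a backward step, we read $M$. Since $M$ has no rotational symmetry, $G$ determines the
pairing.

Let $G_0$ be $G$ without $e_{r+2}$. It consists of the cycle $z$ and three more edges, directed away
from $z$. Give its vertices heights $\eta\in\Z/q$ which increase by $1$ along every edge, with $\eta=0$
at level $q-3$. The three vertices of the top level have either one parent or two. So the three extra
edges form one of the following:
\begin{itemize}
\item[(I)] a path of length two attached to $z$ at height $0$, and an edge attached at height $1$;
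\item[(II)] one edge attached at height $0$, and two edges attached at height $1$;
\item[(III)] a tripod attached by one of its ends at height $0$.
\end{itemize}

The complement of $G_0$ is an annulus. Let $U$ be the cyclic word read on the side which follows $z$
forwards, and $V$ the word on the other side. The edge $e_{r+2}$ crosses the annulus, joining a corner
$a$ of $U$ to a corner $b$ of $V$. Write $U_a$ and $V_b$ for the words read starting from these corners.
Up to one global sign, the factor $(z\cdot z')\chi(n)$ in (\ref{E:term}) is as follows:
$$\begin{array}{lll}
\mbox{direction}&\mbox{word of the face}&(z\cdot z')\chi(n)\\ \hline
a\to b & U_a\,x\,V_b\,y & +\chi(\eta(a)-\eta(b)+1)\\
b\to a & U_a\,y\,V_b\,x & -\chi(\eta(b)-\eta(a)+1)
\end{array}$$
Therefore $\Phi_{W_c}\langle T\rangle$ is a nonzero constant times the sum of these terms, taken over all
embedded graphs $G_0$, corners $a,b$ and directions for which the word of the face is $M$.

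\medskip
{\sc Step 4: The count.} Suppose first that the three extra edges lie on the same side of $z$, as
they always do in case (III). Then $U=x^q$ or $V=y^q$. Moving the corner on that side leaves the word
unchanged, while its height runs through $\Z/q$. These terms cancel, because $\sum_{n\in\Z/q}\chi(n)=0$.

In the remaining terms, $U_a$ has $k$ letters $y$ and $q+k$ letters $x$, with $k=1$ or $2$. For the
direction $a\to b$, it is a subword of $M$ preceded by $y$ and followed by $x$. There are exactly three
such subwords:
$$x^qyx,\qquad x^2yx^{q-1},\qquad x^2yx^qy .$$
For the direction $b\to a$ we get their reversals.

If $k=1$, then $V=x^2y^{q+2}$ in each case. So we are in case (I), with the single edge on the side $U$
and the path on the side $V$. If $k=2$, then $U=x^2yx^qy$. So we are in case (II), with edges at heights
$0$ and $1$ on the side $U$, and an edge at height $1$ on the side $V$. This determines all the heights:
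$$\begin{array}{cllccr}
\mbox{direction}&U_a&V_b&\eta(a)&\eta(b)&\mbox{term}\\ \hline
a\to b& x^qyx & y^{q+2}x^2 &2&2& \chi(1)\\
a\to b& x^2yx^{q-1} & yx^2y^{q+1} &0&1& \chi(0)\\
a\to b& x^2yx^qy & xy^{q+1} &0&1& \chi(0)\\
b\to a& xyx^q & x^2y^{q+2} &1&0& -\chi(0)\\
b\to a& x^{q-1}yx^2 & y^{q+1}x^2y &3&1& -\chi(-1)\\
b\to a& yx^qyx^2 & y^{q+1}x &2&2& -\chi(1)
\end{array}$$
The total is $\chi(0)-\chi(1)=1-\cos(2\pi/q)\ne0$. This proves Proposition~\ref{P:wheel}, and with it
Theorem~\ref{T:main}. $\Box$

\section{Independent Roots and Intersection Graphs} \label{S:size}

In this section we assume that $\Delta_K$ has multiplicatively independent roots
$\alpha_1,\dots,\alpha_g$. This holds, for example, if $\Delta_K$ has degree $2G\ge2g\ge6$ and its Galois
group is the full group of signed permutations of the $G$ pairs of roots. Indeed, the rational
multiplicative relations form a subrepresentation of an irreducible representation, and the roots are
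not all roots of unity since the group is not abelian. We will prove two theorems.

\begin{thm} \label{T:three}
If $\Delta_K$ has three multiplicatively independent roots, then Theorem~\ref{T:main} holds with $g=3$.
\end{thm}

\begin{thm} \label{T:many}
Let $g$ be sufficiently large, and let $\Delta_K$ have $g$ multiplicatively independent roots. Then the
differences $Z_g(K')-Z_g(-K')$, with $K'$ $S$-equivalent to $K$, span a space of dimension at least
$(g!)^2/3^g$.
\end{thm}

A {\it marked weight system} is a function $w(\Gamma,v)$ of a vertex-oriented graph and a basis $v$ of
$H$, satisfying $AS$ and $IHX$. It is {\it odd} if $w(\Gamma,-v)=-w(\Gamma,v)$.

Let $T$ be a tree with $2g$ legs labeled $x_1,y_1,\dots,x_g,y_g$, as in Lemma~\ref{L:labels}. Join each
$x_i$ to $y_i$ by an edge $e_i$. This gives a graph $\Gamma_T$ with the basis $e=(e_1,\dots,e_g)$, and we
write $w(T)=w(\Gamma_T,e)$.

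\begin{lem} \label{L:marked}
For every odd marked weight system $w$ there is an odd functional $\Phi$ on $\A_g$ such that
$\Phi\langle T\rangle=w(T)$ for all these trees $T$.
\end{lem}
{\sc Proof:} Suppose a flag of length $g$ is represented by a basis $v$ with $P(v_i)=\alpha_i$. Then $P$
is injective, so $v$ is unique, and we put $W(\Gamma,\F)=w(\Gamma,v)$. Put $W=0$ on all other flags.
This is an odd flagged weight system.

By Lemma~\ref{L:support}, only the pairing which joins each $x_i$ to $y_i$ contributes to
$\Phi_W\langle T\rangle$. Moreover $P(e_i)=\alpha_i$, so $v=e$. The residue is the product of the
residues of the $g$ beads. This is a nonzero number independent of $T$, and we divide $\Phi_W$ by it.
$\Box$

\medskip
{\sc Proof of Theorem~\ref{T:three}:} We use the tetrahedron cycle of Kontsevich's graph complex. Draw the
tetrahedron on an oriented sphere, which orients its vertices, and choose an orientation of $H$. A
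rotation preserves both structures. A reflection reverses all four vertices, so its $AS$ sign is $+1$.
It acts on homology by minus an odd permutation of the faces, which has determinant $(-1)^3(-1)=1$.

So we may define $w(\Gamma,v)=\pm1$ on this graph, according to the orientation of the basis $v$. We
extend $w$ by $AS$, and put $w=0$ on all other graphs. Since $g=3$, this function is odd.

Consider an $IHX$ relation containing a tetrahedron. It contains exactly two. After contracting the
middle edge we can exchange two parallel edges, and this symmetry exchanges the two tetrahedra. It
transposes two half-edges at the 4-valent vertex, in which the relation is antisymmetric, and it
reverses one trivalent vertex. So it takes one tetrahedral term to the other with coefficient $+1$. It
acts on $H$ with determinant $-1$, so the two values of $w$ cancel.

Thus $w$ is an odd marked weight system. Let $T$ have a central vertex whose three neighbors carry the
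pairs of legs $(y_1,x_2)$, $(y_2,x_3)$ and $(y_3,x_1)$. Then $\Gamma_T$ is a tetrahedron, so $w(T)\ne0$.
Now apply Lemmas~\ref{L:marked} and~\ref{L:criterion}. $\Box$

\medskip
For an explicit example, let $K$ be the connected sum of the pretzel knots $P(-3,3,-3)$, $P(-5,5,-5)$
and $P(-9,9,-9)$. Each summand equals its reverse, so $K=-K$. The Seifert matrices of the summands are
$\left(\begin{smallmatrix}0&n\\ n-1&0\end{smallmatrix}\right)$ for $n=2,3,5$. Hence the six band
meridians are eigenvectors of $t$, with eigenvalues $2$, $3/2$, $5/4$ and their inverses. They can serve
as the $x_i$ and $y_i$. Let $C$ be the clasper with these six leaves, shaped like the tree $T$ above.

\begin{cor}
The knot $K_C$ satisfies $Z_3(K_C)\ne Z_3(-K_C)$, and the difference lies in the kernel of the hair map.
\end{cor}
{\sc Proof:} By (\ref{E:delta}), the difference is $\pm(\langle T\rangle-\iota\langle T\rangle)$, which we
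have just shown to be nonzero. Its image consists of 3-loop diagrams with an odd number of legs, and
these vanish by \cite{mo}. $\Box$

\medskip
So $Z_3$ is a strictly stronger knot invariant than the 3-loop part of the Kontsevich integral.
Patureau-Mirand~\cite{pm} showed that the hair map is not injective, using a zero divisor in Vogel's
algebra and many more loops.

To prove Theorem~\ref{T:many} we return to chord diagrams. Consider diagrams $D$ with $g$ numbered and
oriented chords, that is, cyclic words in the letters $x_i,y_i$ using each letter once. Thickening $D$
gives an oriented surface with a homology basis. Its {\it type} $\tau(D)$ consists of the intersection
matrix and the multiset of classes of its boundary components, written in this basis. The matrix is a
signed adjacency matrix of the intersection graph of $D$. Let $D^*$ be $D$ with every chord reversed.
It has the same matrix as $D$, and the opposite boundary classes.

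A {\it split} of a graph is a partition of its vertices into two sets, each of size at least two, such
that the edges between the sets form a complete bipartite graph. A connected graph with no split is
{\it prime}. By a theorem of Bouchet~\cite{bo} (see also \cite{cl}), a prime intersection graph
determines its diagram of numbered, unoriented chords up to reflection. Call $D$ {\it rigid} if its
intersection graph is prime and contains a triangle, and its surface has at least three boundary
components.

\begin{lem} \label{L:rigid}
If $D$ is rigid and $\tau(D')=\tau(D)$, then $D'=D$.
\end{lem}
{\sc Proof:} The product of the three intersection numbers around a triangle does not depend on the
orientations of the chords, and it changes sign under reflection. So by Bouchet's theorem $D'$ is $D$
with some chords reversed. The matrices agree and the graph is connected, so $D'$ is $D$ or $D^*$.

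The only linear relation among the boundary classes is that their sum is zero. As there are at least
three of them, none is the negative of a boundary class. Hence $\tau(D^*)\ne\tau(D)$. $\Box$

\begin{lem} \label{L:count}
For large $g$ there are at least $2^{g-4}((g-1)!)^2$ rigid diagrams.
\end{lem}
{\sc Proof:} Let $n=g-1$. Given a permutation $\pi$ of $n$ letters, draw chord $1$ as a diameter, and
draw $n$ chords across it which intersect according to the inversions of $\pi$. Suppose $\pi$ is
{\it simple}, meaning that it takes no interval of length between $2$ and $n-1$ to an interval.
Equivalently, its inversion graph has no set of between $2$ and $n-1$ vertices which all have the same
neighbors outside the set. In a split of our intersection graph, the part not containing chord $1$
would be such a set. So the graph is prime. Any inversion forms a triangle with chord $1$. The
proportion of simple permutations tends to $e^{-2}>1/8$ (see \cite{aak}).

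Now remove chord $1$ and cut the disk along it. This changes the number of boundary components by at
most two. It leaves two disks joined by $n$ bands, whose boundary components are the cycles of a product
of two $n$-cycles. If $\pi$ is uniformly distributed, so is one of the two $n$-cycles. By
\cite{st,za}, the product has $j$ cycles with probability at most twice the probability that a random
permutation of $n+1$ letters does. For fixed $j$ this tends to zero.

So at least $n!/8$ permutations give rigid diagrams. For each of them we can number and orient the $n$
chords in $2^nn!$ ways. $\Box$

\medskip
{\sc Proof of Theorem~\ref{T:many}:} For rigid $D$, let $w_D(\Gamma,v)$ be the signed number of thickenings
of $\Gamma$ which have type $\tau(D)$ in the basis dual to $v$. As in (\ref{E:thick}), this is a marked
weight system. Also $w_{D^*}(\Gamma,v)=w_D(\Gamma,-v)$, so $w_D-w_{D^*}$ is odd.

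The $2^{2g-2}$ thickenings of $\Gamma_T$ are the planar embeddings of $T$, and they put the legs in
distinct cyclic orders. By Lemma~\ref{L:rigid}, $w_D(T)=\pm1$ if $D$ is one of these orders, and
$w_D(T)=0$ otherwise.

Form the matrix with entries $w_D(T)-w_{D^*}(T)$, with a row for each rigid $D$ and a column for each
tree $T$. Each column has at most $2^{2g-1}$ nonzero entries. We claim that no row is zero. The word
$D^*$ is not $D$. It is not the reflection of $D$ either, since reflection negates the intersection
matrix. So some two letters are adjacent in $D$ but not in $D^*$. Choose a planar tree with boundary
word $D$ in which these two legs meet at a vertex. Then $w_D(T)\ne0$ and $w_{D^*}(T)=0$.

A set of columns spanning the column space must have a nonzero entry in every row. By
Lemma~\ref{L:count}, the rank is therefore at least $((g-1)!)^2/2^{g+3}$, which exceeds $(g!)^2/3^g$ for
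large $g$. By Lemma~\ref{L:marked}, the elements $\langle T\rangle-\iota\langle T\rangle$ span a space of
at least this dimension. By (\ref{E:delta}) and linearity in the labels, they lie in the span of the
$\delta_g(K')$. $\Box$

\section{Questions} \label{S:questions}

Our functionals are residues at points away from $t=1$, while Vassiliev invariants are Taylor
coefficients at $t=1$. So we have not decided whether Vassiliev invariants detect orientation. The
theorems do restrict how the opposite could be proved. An argument that diagrams with an odd number of
legs vanish must use some step which fails for beads in $R$, and this is already so at three loops.

When $\Delta_K=1$ the beads of $Z_g(K)$ are Laurent polynomials, and all of our residues vanish.

\begin{quest}
Is there a knot with $\Delta_K=1$ and $Z_g(K)\ne Z_g(-K)$ for some $g$?
\end{quest}

The number three in Theorem~\ref{T:three} is the least for which an odd functional exists, since the
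symmetries of the two 2-loop graphs make $\iota$ the identity on $\A_2$. We do not know whether the
number eight in Theorem~\ref{T:main} can be lowered.

\begin{quest}
What is the least $g$ for which $Z_g$ detects the orientation of a knot of genus one? Does some $Z_g$
distinguish Trotter's pretzel knots from their reverses?
\end{quest}

Finally, the invariants $\Phi\circ Z_g$ see the surgeries on trees, which change the nilpotent quotients
of the commutator subgroup of the knot group. This suggests that some of them have a classical
description, which would make them much easier to compute.

\begin{quest}
Can the 3-loop residue of Theorem~\ref{T:three} be expressed in terms of these nilpotent quotients,
together with the peripheral structure?
\end{quest}

\end{document}
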